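# A global structure theorem for all ergodic systems and all joinings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Foreman and Weiss proved that odometer based systems and circular systems have the same synchronous and anti-synchronous joinings. We construct a functor defined on all ergodic actions of any countable amenable group and on all their joinings, and we determine every joining between its values. Up to weak limits of powers, it creates no new factor maps. Its values can be taken to be circular systems, weakly mixing $C^\infty$ diffeomorphisms of the disc with any prescribed Liouville rotation number, or weakly mixing real-analytic diffeomorphisms of the torus. Consequently, isomorphism of such diffeomorphisms is Borel bireducible with isomorphism of all measure-preserving transformations.

## 1. Introduction

### Previous results

The Global Structure Theorem of Foreman and Weiss [FW2] compares two categories.

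- The objects of the first are the ergodic odometer based systems. These represent the finite-entropy ergodic transformations with an odometer factor [FW4].
- The objects of the second are the ergodic circular systems. These are symbolic extensions of a specially constructed rotation. Under uniformity and growth conditions they have smooth models [FW1].

The morphisms are the joinings that are *synchronous* or *anti-synchronous*: they induce the identity, or a fixed reflection, on the odometer or the rotation. The theorem gives an isomorphism of categories that preserves factor maps, isomorphisms, weakly mixing extensions and compact extensions. It says nothing about other joinings. In particular, it does not say that two systems are isomorphic exactly when their images are.

Later work handles the other isomorphisms for special families of systems indexed by trees. Isomorphism of ergodic transformations is a complete analytic set of pairs [FRW]. The same holds for ergodic surface diffeomorphisms [FW3], for real-analytic ones [BK2], for weakly mixing ones [Ku], and for Kolmogorov and mixing diffeomorphisms in higher dimension [GK1, GK2]. These theorems do not reduce the isomorphism *relation* of abstract systems to that of diffeomorphisms.

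For abstract systems more is known. Isomorphism of ergodic transformations is turbulent, and hence not classifiable by countable structures [FW0]. The survey [Fo, §7.1] records Borel reductions of graph isomorphism, and of isomorphism of free $\mathbb Z^d$-actions, to isomorphism of transformations. The smooth counterpart of [FW0] is posed as a problem in [FW3, Problem 1]; see also [Ku, §1].

### New results

Let $\mathbb T=\mathbb R/\mathbb Z$, with Lebesgue measure $m$. Throughout, $\Gamma$ is a countable amenable group and $\tau$ is an automorphism of $\Gamma$ with $\tau^2=\mathrm{id}$. The basic case is $\Gamma=\mathbb Z$, $\tau(\gamma)=-\gamma$.

An *action* $a$ is a measure-preserving Borel action of $\Gamma$ on a standard probability space $(Y_a,\nu_a)$. Put $(Z_a,\mu_a)=(\mathbb T\times Y_a,m\times\nu_a)$. Points of $Z_a\times Z_b$ are written $(z,z')=((x,y),(x',y'))$. For a joining $\rho$ of $a$ and $b$, and for $t\in\mathbb T$, define two measures on $Z_a\times Z_b$:

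- $\mathcal F(\rho)$ is the law of $((x,y),(x,y'))$ under $m\times\rho$;
- $\lambda_t$ is the law of $((x,y),(x+t,y'))$ under $m\times\nu_a\times\nu_b$.

The construction has two variants, called *untwisted* and *twisted*.

**Theorem A.** Let $\alpha$ be any irrational. In each variant there are a subgroup $H\subset\mathbb T$, with a Polish group topology in which $\mathbb Z\alpha$ is dense, and for every action $a$ a continuous homomorphism $\varphi^a:H\to\mathrm{Aut}(Z_a,\mu_a)$, such that $\mathcal F(a):=\varphi^a_\alpha$ has the following properties for all ergodic $a,b$.

1. $\mathcal F(a)$ is ergodic. In the untwisted variant it is an extension of the rotation by $\alpha$. In the twisted variant it is weakly mixing.
2. The map $\rho\mapsto\mathcal F(\rho)$ is an affine homeomorphism from **all** joinings of $a,b$ onto the joinings of $\mathcal F(a),\mathcal F(b)$ carried by $\{x=x'\}$. It preserves identities, adjoints and composition.
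3. The following is a list, without repetition, of **all** ergodic joinings of $\mathcal F(a),\mathcal F(b)$:
   - $\rho^t:=(\mathrm{id}\times\varphi^b_t)_*\mathcal F(\rho)$, where $t\in H$ and $\rho$ is an ergodic joining of $a,b$;
   - in the twisted variant, $\mu_a\times\mu_b$; in the untwisted variant, $\lambda_t$ for $t\notin H$.
4. Suppose $\nu_b$ is not a point mass. The factor maps $\mathcal F(a)\to\mathcal F(b)$ are exactly the maps $\varphi^b_t\circ(\mathrm{id}\times\psi)$, where $t\in H$ and $\psi:a\to b$ is a factor map. The group $\varphi^b(H)$ is the weak closure of the powers of $\mathcal F(b)$. In particular
$$a\cong b\iff\mathcal F(a)\cong\mathcal F(b),$$
and the centralizers satisfy $C(\mathcal F(b))\cong H\times C(b)$.
5. Every factor of $\mathcal F(a)$ for which $x$ is measurable comes from a factor of $a$. A factor map $\psi:a\to b$ is a weakly mixing extension, or a compact extension, if and only if $\mathrm{id}\times\psi$ is.
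6. The map $(x,y)\mapsto(-x,y)$ is an isomorphism from $\mathcal F(a\circ\tau)$ to $\mathcal F(a)^{-1}$.

For $\Gamma=\mathbb Z$, item 6 says $\mathcal F(T^{-1})\cong\mathcal F(T)^{-1}$. Thus item 3 also classifies all joinings with inverses, which replaces the anti-synchronous part of [FW2].

Let $\mathrm{Act}(\Gamma)$ be the Polish space of actions on a fixed non-atomic standard probability space. Let $M$ be a compact connected manifold of dimension $d\ge2$, possibly with boundary. Assume that $M$ has a smooth probability volume preserved by an effective smooth circle action $(R_t)$. Examples are the disc, the annulus, $S^2$ and $\mathbb T^d$.

**Theorem B.** Fix either variant.

1. For every Liouville $\alpha$, the functor can be chosen so that there is a Borel map $a\mapsto f^a$ from $\mathrm{Act}(\Gamma)$ to the volume-preserving $C^\infty$ diffeomorphisms of $M$, with $f^a\cong\mathcal F(a)$ and $f^a=R_\alpha$ on $\partial M$.
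2. For $M=\mathbb T^2$ and a dense $G_\delta$ set of $\alpha$, the same holds with every $f^a$ real-analytic.

On the disc the Liouville condition is necessary. A Diophantine boundary rotation number rules out ergodicity, by Herman's last geometric theorem [FK].

**Theorem C.** There are an untwisted functor as in Theorem A and a single circular subshift $\mathbb K$, in the sense of [FW2], such that every $\mathcal F(a)$ is isomorphic to $\mathbb K$ with a non-atomic invariant measure. The joinings $\mathcal F(\rho)$ become synchronous joinings. The same functor has smooth and real-analytic models as in Theorem B.

**Corollary D.** The measure-isomorphism relations on the following classes are Borel bireducible:

- all invertible measure-preserving transformations of $[0,1]$;
- the ergodic ones;
- the weakly mixing volume-preserving $C^\infty$ diffeomorphisms of $M$;
- the weakly mixing area-preserving real-analytic diffeomorphisms of $\mathbb T^2$.

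Isomorphism on $\mathrm{Act}(\Gamma)$, for any countable amenable $\Gamma$, Borel reduces to each of them. None of them is classifiable by countable structures.

Compared with [FW2], we remove the odometer factor, the entropy bound, the restriction to $\mathbb Z$, the restriction on joinings on both sides, and the special form of $\alpha$. Our functor is a new one, and its image is not the class of all circular systems. We do not claim that $\mathcal F(T)\cong T$, so the smooth realization problem is not addressed.

**Sources of the method.** We use approximation by conjugation [AK], with polynomial estimates as in [FS] and shears as in [BK1]. The systems $\mathcal F(a)$ are Rokhlin cocycle extensions. Controlling their joinings by comparing a cocycle with its translates is an idea found in [LL, LMN]. The random words are in the spirit of Ornstein's random spacers and of [dJ]. Lemma 5 plays a role similar to the small word property of [FW4].

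## 2. The construction

We write $\|t\|$ for the distance from $t$ to the integers. Groups $\mathrm{Aut}(Z)$ carry the weak topology.

### 2.1 Parameters

**Lemma 1.** Let $A$ be a finite set with an involution $c\mapsto\bar c$, and let $\varepsilon>0$. For every large even $L$ there is $\omega:\mathbb Z/L\to A$ such that:

- $\omega(-1-i)=\overline{\omega(i)}$ for all $i$;
- for every $j\neq0$, the law of $(\omega(i),\omega(i+j))$, with $i$ uniform, is within $\varepsilon$ in $\ell^1$ of the uniform law on $A^2$.

*Proof.* Choose $\omega(0),\dots,\omega(L/2-1)$ independently and uniformly, and extend by the symmetry. Fix $j\ne0$. The pair $(\omega(i),\omega(i+j))$ is uniform on $A^2$ unless $2i\equiv-1-j$, which excludes at most two $i$. Changing one of the independent variables changes the number of occurrences of a given pair by at most $4$.

By McDiarmid's inequality, for large $L$ the frequency of a given pair differs from $|A|^{-2}$ by more than $\varepsilon|A|^{-2}$ with probability at most $2e^{-cL}$, where $c=c(|A|,\varepsilon)>0$. Take a union bound over all $j$ and all pairs. ∎

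Fix an enumeration of $\Gamma$. Choose successively finite nonempty sets $F_n=\tau F_n\subset\Gamma$ such that
$$|\gamma F_n\triangle F_n|\le2^{-n}|F_n| \tag{1}$$
whenever $\gamma\in F_1\cdots F_{n-1}$ or $\gamma$ is among the first $n$ elements of $\Gamma$. One can take $F_n=F\cup\tau F$ for a sufficiently invariant left Følner set $F$.

We now choose integers $L_n,q_n,r_n$ and words $\omega_n$. Start with $r_0=1$, and write $P_n=\frac1{r_n}\mathbb Z/\mathbb Z$. At stage $n\ge1$ put
$$A_n=\{0\}\times F_n\quad\text{(untwisted)},\qquad A_n=P_{n-1}\times F_n\quad\text{(twisted)},$$
with the involution $(s,\gamma)\mapsto(-s,\tau\gamma)$. First choose $L_n\ge2^n$ and $\omega_n:\mathbb Z/L_n\to A_n$ by Lemma 1, with $\varepsilon=2^{-n}$. Then choose a positive multiple $q_n$ of $r_{n-1}$, and put $r_n=L_nq_n$. Note that $\omega_n$ is chosen before $q_n$.

Define
$$|t|_H=\|t\|+\sum_{n\ge1}L_n\|q_nt\|,\qquad H=\{t\in\mathbb T:|t|_H<\infty\},\qquad P=\bigcup_nP_n .$$
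Then $H$ is a group containing $P$. It is complete for the metric $|t-t'|_H$, by Fatou's lemma. Since $r_0+\dots+r_n\le2r_n$,
$$|t|_H\le2r_n\|t\|+\sum_{k>n}L_k\|q_kt\|. \tag{2}$$

Call the parameters *admissible for $\alpha$* if $\sum_n r_{n-1}/q_n<\infty$, $\alpha\in H$, and the closure of $\mathbb Z\alpha$ in $H$ contains $P$.

In that case $P$ is dense in $H$. Indeed, given $t\in H$, take the nearest multiple $p$ of $1/q_{n+1}$. Then (2) gives
$$|t-p|_H\le 2r_n/q_{n+1}+\sum_{k>n}L_k\|q_kt\|\to0 .$$
So $H$ is Polish, and both $P$ and $\mathbb Z\alpha$ are dense in it.

**Lemma 2.** Let $\alpha$ be irrational. Let $N_n\ge1$ be least such that $\{j\alpha:0\le j\le N_n\}$ is $2^{-n}/r_n$-dense in $\mathbb T$. The parameters are admissible provided that, for all $n\geq1$,
$$q_n\ge2^nr_{n-1},\qquad N_{n-1}L_n\|q_n\alpha\|\le2^{-n}. \tag{3}$$

*Proof.* The first two conditions of admissibility are immediate. For $p\in P_n$, choose $j\le N_n$ with $\|p-j\alpha\|\le2^{-n}/r_n$. The sequence $N_n$ is nondecreasing, and $q_kp=0$ for $k>n$. So (2) and (3) give $|p-j\alpha|_H\le3\cdot2^{-n}$. Let $n\to\infty$. ∎

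For any irrational $\alpha$, condition (3) can be met at each stage by a multiple $q_n$ of $r_{n-1}$. Until the end of §3, fix any admissible parameters.

### 2.2 The action of $H$

An *$n$-cell* is an interval $[j/r_n,(j+1)/r_n)\subset\mathbb T$. Define the digit
$$i_n(x)=\lfloor r_nx\rfloor\bmod L_n .$$
It is $1/q_n$-periodic. For $t\in\mathbb T$, the set $\{x:i_n(x+t)\ne i_n(x)\}$ meets each $n$-cell in an interval, and
$$m\{x:i_n(x+t)\ne i_n(x)\}=\min(1,L_n\|q_nt\|). \tag{4}$$

The group $\mathbb T\times\Gamma$ acts on $Z_a$ by $(s,\gamma)(x,y)=(x+s,\gamma y)$. Write $R_t(x,y)=(x+t,y)$, and define
$$\kappa_n(x,y)=\omega_n(i_n(x))\,(x,y),\qquad K_n=\kappa_1\cdots\kappa_n,\qquad K_0=\mathrm{id}.$$
The map $\kappa_n$ moves $x$ by a multiple of $1/q_n$, so it preserves $i_k$ for all $k\ge n$. Hence it is a Borel bijection preserving $\mu_a$. It commutes with $R_{1/q_n}$.

For $z=(x,y)$ write $z_n=(x_n,y_n)=K_n^{-1}z$. We shall use two facts.

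- $i_k(x_n)=i_k(x)$ for $k\ge n$.
- Over each $n$-cell, $K_n$ acts as a single element of $P_n\times F_1\cdots F_n$. In the untwisted variant its first coordinate is $0$.

The maps $K_nR_tK_n^{-1}$ and $K_{n-1}R_tK_{n-1}^{-1}$ agree at $z$ unless $i_n(x_n+t)\ne i_n(x_n)$. For $t\in H$, (4) and Borel–Cantelli show that the sequence $K_nR_tK_n^{-1}z$ is eventually constant for almost every $z$. Define
$$\varphi_t=\varphi^a_t=\lim_nK_nR_tK_n^{-1}.$$
The limit also exists in the complete bi-invariant metric $\mu_a\{S\ne S'\}$ on $\mathrm{Aut}(Z_a)$. So $\varphi:H\to\mathrm{Aut}(Z_a)$ is a homomorphism. It is weakly continuous, because $\mu_a\{\varphi_t\ne R_t\}\le|t|_H$.

Put $Q_n=\frac1{q_{n+1}}\mathbb Z/\mathbb Z$, so that $P_n\subset Q_n\subset P_{n+1}$. Then
$$\varphi_p=K_nR_pK_n^{-1}\quad\text{everywhere, for }p\in Q_n. \tag{5}$$
This map preserves $i_k$ for $k>n$. In particular, $P$ acts on $\mathbb T\times Y_a$ by Borel bijections that do not depend on $\nu_a$.

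The first coordinate of $\varphi_t(x,y)$ is $\beta_t(x)$, where $\beta$ is the action obtained from a one-point space $Y$. For $t\ne0$ we have $\beta_tx\ne x$ almost everywhere, since $(\beta_tx)_n=x_n+t$ for large $n$. In the untwisted variant $\beta_tx=x+t$.

**Replacing $\mathbb Z$ by $P$.** If $\lambda$ has marginals $\mu_a,\mu_b$, then $\lambda(\varphi^a_tA\times\varphi^b_tB)$ is continuous in $t\in H$. Hence invariance of $\lambda$ under the diagonal action of $\mathbb Z\alpha$, of $H$, or of $P$ are equivalent. When they hold, the representation of $H$ on $L^2(\lambda)$ is continuous, so the three groups have the same invariant functions. The same applies to $L^2(\mu_a)$. We may therefore compute joinings and ergodicity using the locally finite group $P$.

## 3. Proof of Theorem A

### 3.1 Averages over $P_n$

Let $E_n$ denote averaging over the action of $P_n$, either on $Z_a$ or diagonally on $Z_a\times Z_b$.

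A *test function* is $f(x,y)=u(x)v(y)$, where $|u|,|v|\le1$, $v$ is Borel, and $u$ is constant on $k$-cells for some $k$. Put
$$V_n(z)=\frac1{|F_n|}\sum_{\gamma\in F_n}v(\gamma y_n).$$
Let $\tilde u=u$ in the untwisted variant, and let $\tilde u$ be the constant $m(u)$ in the twisted variant. Primes refer to a second test function, on $Z_b$.

**Lemma 3.** For fixed test functions, the following hold as $n\to\infty$, with errors uniform in $z,z'$.

(a) $E_nf(z)=m(u)V_n(z)+o(1)$.

(b) If $i_n(x)\ne i_n(x')$, then
$$E_n(f\otimes f')(z,z')=V_n(z)V'_n(z')\int\tilde u(\xi)\,\tilde u'(\xi+x'-x)\,d\xi+o(1).$$

*Proof.* Take $n>k$ and put $f_n=f\circ K_{n-1}$. Then
$$f_n(\xi,y)=u_n(\xi)\,v(G(\xi)y).$$
Here $G$ is constant on $(n-1)$-cells and takes values in $F_1\cdots F_{n-1}$. The function $u_n$ is $u$ composed with a permutation of these cells, which is the identity in the untwisted variant. In the twisted variant $P_{n-1}$ permutes these cells simply transitively. Averaging first over $\gamma$ by (1), and then over $s$, gives
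$$\frac1{|A_n|}\sum_{(s,\gamma)\in A_n}f_n(\xi+s,\gamma y_n)=\tilde u(\xi)V_n(z)+O(2^{-n}). \tag{6}$$

Write $p\in P_n$ as $j/q_n+i/r_n$, with $0\le j<q_n$ and $0\le i<L_n$. By (5),
$$f(\varphi_pz)=f_n(x_n+p+s,\gamma y_n),\qquad\text{where }(s,\gamma)=\omega_n(i_n(x)+i).$$
For all but at most $r_{n-1}$ values of $j$, the points $x_n+p$ and $x_n+j/q_n$ lie in the same $(n-1)$-cell for every $i$. Translation by $s$ preserves this property. So we may replace $p$ by $j/q_n$ in the first argument of $f_n$, at an average cost $O(r_{n-1}/q_n)=o(1)$. Do the same for $z'$.

Now fix $j$ and average over $i$. By Lemma 1, the law of $(s,\gamma)$ is within $2^{-n}$ of uniform on $A_n$. If $i_n(x)\ne i_n(x')$, the law of $((s,\gamma),(s',\gamma'))$ is within $2^{-n}$ of uniform on $A_n^2$. By (6), the two averages are therefore, up to $O(2^{-n})$,
$$\tilde u(x_n+j/q_n)V_n(z)\qquad\text{and}\qquad\tilde u(x_n+j/q_n)\,\tilde u'(x'_n+j/q_n)\,V_n(z)V'_n(z').$$

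Finally, average over $j$. This gives Riemann sums of step functions with a bounded number of jumps. In the untwisted variant $x'_n-x_n=x'-x$, and in the twisted variant $\tilde u,\tilde u'$ are constant. Both claims follow. ∎

**Lemma 4.** Let $\Gamma$ act by Borel maps on a standard Borel space $Y$. The $P$-invariant probability measures on $\mathbb T\times Y$ are exactly the measures $m\times\nu$ with $\nu$ a $\Gamma$-invariant probability measure. The $P$-invariant functions in $L^2(m\times\nu)$ are exactly the $\Gamma$-invariant functions of $y$.

*Proof.* Lemma 3 is pointwise and uses no measure on $Y$. Let $\lambda$ be $P$-invariant, with marginal $\nu$ on $Y$. Integrating Lemma 3(a) with $u=1$ gives $\lambda(V_n)\to\nu(v)$. For general $u$ it then gives $\lambda(u\otimes v)=m(u)\nu(v)$. So $\lambda=m\times\nu$. By (1), replacing $v$ by $v\circ\gamma$ changes $V_n$ by $o(1)$. Hence $\nu$ is invariant. The converse is clear from (5).

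The affine bijection $\nu\mapsto m\times\nu$ preserves extreme points, that is, ergodic measures. So it carries the ergodic decomposition of $\nu$ to that of $m\times\nu$. This proves the last claim. ∎

In particular, $\mathcal F(a)$ is ergodic when $a$ is.

**Proof of item 2.** The set $\{x=x'\}\subset Z_a\times Z_b$ is the $P$-space associated with the diagonal $\Gamma$-action on $Y_a\times Y_b$. So Lemma 4 gives the bijection. It is affine and continuous between compact spaces of joinings, hence a homeomorphism. If $\rho$ has Markov operator $\Pi$, then $\mathcal F(\rho)$ has Markov operator $\mathrm{Id}\otimes\Pi$. So identities, adjoints and composition are preserved. ∎

### 3.2 All ergodic joinings

**Proof of items 3 and 1.** Let $\lambda$ be an ergodic joining of $\mathcal F(a)$ and $\mathcal F(b)$. The operator $E_n$ is the conditional expectation onto the $P_n$-invariant sets. By the reverse martingale theorem, $E_nh\to\lambda(h)$ almost everywhere for each bounded Borel $h$.

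The set
$$D=\{(z,z'):i_n(x)\ne i_n(x')\text{ for infinitely many }n\}$$
is $P$-invariant, so it has measure $0$ or $1$.

*Case 1: $\lambda(D)=1$.* Lemma 3(a) with $u=1$ gives $V_n\to\nu_a(v)$ and $V'_n\to\nu_b(v')$ almost everywhere. At almost every point, Lemma 3(b) applies along a subsequence. Therefore, for almost every $(z,z')$,
$$\lambda(f\otimes f')=\nu_a(v)\nu_b(v')\int\tilde u(\xi)\,\tilde u'(\xi+x'-x)\,d\xi .$$
In the twisted variant this says $\lambda=\mu_a\times\mu_b$. In the untwisted variant the invariant function $x'-x$ equals a constant $t$, and $\lambda=\lambda_t$. Here $t\notin H$, since otherwise (4) and Borel–Cantelli would give $\lambda(D)=0$.

*Case 2: $\lambda(D)=0$.* Put $\theta_n=x'_n-x_n$. By (5), $\theta_n$ is $Q_n$-invariant. Also $\theta_n=\theta_{n-1}$ whenever $i_n(x)=i_n(x')$. So $\theta_n$ is eventually constant almost everywhere. Its limit is $P$-invariant, and hence equals a constant $t$.

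We claim that $t\in H$. The sets
$$B_n=\{(z,z'):i_k(x)=i_k(x')\text{ for all }k>n\}$$
increase to a set of full measure. The set $B_n$ is $Q_n$-invariant, and $x'_n=x_n+t$ almost everywhere on it. Along a $Q_n$-orbit, $x_n$ runs uniformly through a coset of $Q_n$.

The set in (4) is a union of at most $r_n$ intervals. So on almost every $Q_n$-orbit in $B_n$, the proportion of points with $i_n(x)\ne i_n(x')$ is at least $\min(1,L_n\|q_nt\|)-r_n/q_{n+1}$. Thus
$$\lambda(B_n\setminus B_{n-1})\ge\lambda(B_n)\Big(\min(1,L_n\|q_nt\|)-\frac{r_n}{q_{n+1}}\Big).$$
The left sides have sum at most $1$. Also $\lambda(B_n)\to1$ and $\sum r_n/q_{n+1}<\infty$. Hence $\sum L_n\|q_nt\|<\infty$, as claimed.

Since $x'_n=x_n+t$ for large $n$, we have $x'=\beta_tx$ almost everywhere. So $(\mathrm{id}\times\varphi^b_{-t})_*\lambda$ is an ergodic joining carried by $\{x=x'\}$. By Lemma 4 it equals $\mathcal F(\rho)$ for an ergodic $\rho$. Hence $\lambda=\rho^t$.

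*Every listed measure is an ergodic joining.* For $\rho^t$ this follows from Lemma 4. For the others, note that ergodic components of a joining of ergodic systems are joinings.

In the twisted variant, $(\mu_a\times\mu_b)(D)=1$, because $i_n(x)=i_n(x')$ has probability $1/L_n\le2^{-n}$. So almost all components of $\mu_a\times\mu_b$ fall under Case 1 and equal $\mu_a\times\mu_b$. Taking $b=a$ shows that $\mathcal F(a)$ is weakly mixing.

In the untwisted variant, $\lambda_t$ is a joining whose components are carried by $\{x'=x+t\}$. If $t\notin H$, the two cases show that they all equal $\lambda_t$.

Finally, $\rho^t$ is carried by $\{x'=\beta_tx\}$ and gives $D$ measure zero. It therefore determines $t$ and $\rho$, and differs from the measures of Case 1. ∎

### 3.3 The remaining items

**Proof of item 4.** The graph joining of a factor map is ergodic. Under $\mu_a\times\mu_b$ and under $\lambda_t$, the non-constant variable $y'$ is independent of $z$. So these are not graph joinings.

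The joining $\rho^t$ is a graph exactly when $y'$ is a function of $(x,y)$ under $m\times\rho$. By Fubini, this holds exactly when $\rho$ is the graph of a factor map $\psi$. The resulting map is $\varphi^b_t\circ(\mathrm{id}\times\psi)$, and it is invertible exactly when $\psi$ is.

Thus $(t,\psi)\mapsto\varphi^b_t\circ(\mathrm{id}\times\psi)$ is a continuous bijective homomorphism $H\times C(b)\to C(\mathcal F(b))$. Both groups are Polish, so it is a homeomorphism. Hence $\varphi^b(H)$ is closed, and it is the closure of $\varphi^b(\mathbb Z\alpha)$. ∎

**Proof of item 5.** Let $\mathcal B$ be a factor for which $x$ is measurable. The relatively independent self-joining over $\mathcal B$ is carried by $\{x=x'\}$. By item 2, the conditional expectation onto $\mathcal B$ is $\mathrm{Id}\otimes\Pi$ for an equivariant Markov operator $\Pi$. Then $\Pi$ is an orthogonal projection, hence the conditional expectation onto a factor of $a$.

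Now let $\psi:a\to b$ be a factor map, with fibre measures $\nu_{\psi(y)}$. We use two standard characterizations (see [Gl, Ch. 9]). The extension is weakly mixing if and only if the relative square $a\times_ba$ is ergodic. It is compact if and only if the functions
$$y\mapsto\int k(y,y')h(y')\,d\nu_{\psi(y)}(y'),$$
with $h$ bounded and $k$ a bounded invariant function on $a\times_ba$, have closed span $\mathcal S$ equal to $L^2(\nu_a)$.

The relative square of $\mathcal F(a)$ over $\mathcal F(b)$ is $\mathcal F(a\times_ba)$. By Lemma 4 it has the same invariant functions $k(y,y')$. This proves the claim for weak mixing. The corresponding closed span for $\mathrm{id}\times\psi$ is $L^2(m)\otimes\mathcal S$, which proves the claim for compactness. ∎

**Proof of item 6.** Let $\iota(x,y)=(-x,y)$. For irrational $x$ we have $i_n(-x)=-1-i_n(x)$. The symmetry of $\omega_n$ then gives $\iota\kappa^a_n\iota=\kappa^{a\circ\tau}_n$ almost everywhere. Since $\iota R_t\iota=R_{-t}$, we get $\iota\varphi^a_t\iota=\varphi^{a\circ\tau}_{-t}$. ∎

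## 4. Proof of Theorem B

The same parameters must work for every action. The next lemma makes this possible.

### 4.1 A compact set of representatives

**Lemma 5.** There are a compact set $\mathcal A\subset\mathrm{Act}(\Gamma)$ and a continuous map $a\mapsto a^*$ from $\mathrm{Act}(\Gamma)$ to $\mathcal A$ with $a^*\cong a$.

*Proof.* Take the underlying space to be $[0,1]$. In an order independent of $a$, enumerate the functions
$$y\mapsto\text{the $j$-th binary digit of }a(\gamma)y\qquad(j\ge1,\ \gamma\in\Gamma)$$
as $c^a_1,c^a_2,\dots$. Let $\mathcal P^a_k$ be the partition generated by the first $k$ of them. The digits of $y$ itself are on the list. So $c^a=(c^a_i)_i$ is injective almost everywhere, and the largest measure of an atom of $\mathcal P^a_k$ tends to $0$ uniformly in $a$.

Define
$$\psi_a(y)=\mathrm{Leb}\{y':c^a(y')\le_{\rm lex}c^a(y)\}.$$
This is an automorphism of $[0,1]$ that sends the atoms of $\mathcal P^a_k$, in lexicographic order, to consecutive intervals. Replace $\psi_a$ on each atom by the right endpoint of the corresponding interval. The resulting simple function depends continuously on $a$ in $L^1$, and converges to $\psi_a$ uniformly in $a$ as $k\to\infty$. Hence $\psi_a$ and $a^*=\psi_aa\psi_a^{-1}$ are continuous in $a$.

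Fix an interval $I$, an element $\gamma$, and $\varepsilon>0$. There is $k$ such that, for every $a$, the interval $I$ is within $\varepsilon$ of a union of atoms of $\psi_a\mathcal P^a_k$. There is $k'$ such that, for every $a$, the partition $\mathcal P^a_{k'}$ refines $a(\gamma)\mathcal P^a_k$. So $a^*(\gamma)I$ is within $\varepsilon$ of a union of at most $2^{k'}$ intervals. Such unions form a compact subset of the measure algebra. Therefore $\{a^*(\gamma)I:a\in\mathrm{Act}(\Gamma)\}$ is totally bounded.

By a diagonal argument, every sequence of actions $a^*$ has a subsequence along which $a^*(\gamma)^{\pm1}I$ converges for all $\gamma$ and all rational intervals $I$. That subsequence converges in $\mathrm{Act}(\Gamma)$. Let $\mathcal A$ be the closure of the image. ∎

It now suffices to construct $f^a$ for $a\in\mathcal A$.

### 4.2 Approximating the conjugacies

Let all the actions act on $Y=(0,1)^{d-1}$. We identify $\mathbb T\times Y$ with an open conull subset of the interior of $M$, by an equivariant volume-preserving diffeomorphism.

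For the disc, annulus, sphere and tori these are the usual action-angle coordinates. In general, the principal orbit theorem shows that the interior free orbits form an open conull circle bundle over a connected manifold. Remove from the base the cut locus of a point for a complete metric. What remains is conull and diffeomorphic to $\mathbb R^{d-1}$, and the bundle over it is trivial. The volume is $dx$ times a volume form of mass one on $\mathbb R^{d-1}$. Any two such forms are diffeomorphic [GS], which gives the identification.

On $\mathrm{Aut}(\mathbb T\times Y)$ we use the right-invariant metric
$$\Delta(S,S')=\int\operatorname{dist}(Sz,S'z)\,dz,$$
which induces the weak topology.

Let $I=(0,1)\times Y$ be the open cube. Let $\mathcal D$ be the group of its compactly supported volume-preserving $C^\infty$ diffeomorphisms. We use the classical fact that $\mathcal D$ is weakly dense in $\mathrm{Aut}(I)$ for $d\ge2$. Indeed, permutations of the cubes of regular grids are dense, and each agrees with an element of $\mathcal D$ off a set of arbitrarily small measure (see [AK, BG]).

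For $\chi\in\mathrm{Aut}(I)$ define its $1/q$-periodic copy by
$$\chi^{[q]}\Big(\frac{j+u}q,y\Big)=\Big(\frac{j+u'}q,y'\Big),\qquad(u',y')=\chi(u,y).$$
It commutes with $R_{1/q}$, and $\Delta(\chi^{[q]},\chi'^{[q]})\le\int_I|\chi-\chi'|$.

Fix all choices made before $q_n$. For a multiple $q$ of $r_{n-1}$, let $\kappa^a_{n,q}$ be the map $\kappa_n$ obtained by taking $q_n=q$. Write $\omega_n(\lfloor L_nu\rfloor)=(\sigma(u),g(u))$ for $u\in(0,1)$. Let $y^1$ be the first coordinate of $y$, and let $\zeta\in\mathrm{Aut}(I)$ interchange $u$ and $y^1$. Put
$$\chi_a(u,y)=(u,a(g(u))y),\qquad U(x,y)=(x+\sigma(y^1),y).$$
The values of $\sigma$ are multiples of $1/q$. Therefore $S_q:=(\zeta^{[q]})^{-1}U\zeta^{[q]}$ is the map $(x,y)\mapsto(x+\sigma(qx\bmod1),y)$, and
$$\kappa^a_{n,q}=\chi_a^{[q]}S_q. \tag{7}$$

**Lemma 6.** Let $\eta>0$. For each multiple $q$ of $r_{n-1}$ there is a finite-valued Borel map $a\mapsto h^a_q$ from $\mathcal A$ to the volume-preserving $C^\infty$ diffeomorphisms of $M$, such that $h^a_q$ commutes with $R_{1/q}$ and $\Delta(h^a_q,\kappa^a_{n,q})<\eta$. One can also arrange either of the following.

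(a) Each $h^a_q$ is the identity near $\partial M$. For each $k$, the $C^k$ norms of $(h^a_q)^{\pm1}$ are bounded by a polynomial in $q$ that does not depend on $a$.

(b) If $M=\mathbb T^2$, each $h^a_q$ extends to a biholomorphic automorphism of $(\mathbb C/\mathbb Z)^2$.

*Proof.* (a) Choose a smooth compactly supported $v:Y\to\mathbb R$ with $v(y)\equiv\sigma(y^1)\pmod 1$ off a set of small measure. Let $U'(x,y)=(x+v(y),y)$. Choose $\zeta'\in\mathcal D$ weakly close to $\zeta$, and put
$$S'_q=(\zeta'^{[q]})^{-1}U'\zeta'^{[q]}.$$
The maps $S'_q$ and $S_q$ agree at $((j+u)/q,y)$ whenever the value of $v$ at the $Y$-coordinate of $\zeta'(u,y)$ is $\sigma(u)$ modulo $1$. So they agree off a set whose measure can be made arbitrarily small, uniformly in $q$.

The set $\{\chi_a:a\in\mathcal A\}$ is compact. Choose a finite subset of $\mathcal D$ that approximates it within $\eta/2$ in $L^1$. Let $\chi'_a$ be the first element of this subset within $\eta/2$ of $\chi_a$, and put $h^a_q=\chi_a'^{[q]}S'_q$. By (7) and right invariance,
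$$\Delta(h^a_q,\kappa^a_{n,q})\le\operatorname{diam}(\mathbb T\times Y)\cdot\mathrm{vol}\{S'_q\ne S_q\}+\eta/2<\eta$$
for suitable $v$ and $\zeta'$.

The function $v$ and the finitely many maps $\zeta',\chi'_a$ do not depend on $q$. All factors of $h^a_q$ are supported in a fixed compact subset of $\mathbb T\times Y$. So they extend to $M$, and the chain rule gives the polynomial bounds.

(b) Let $\mathcal G$ be the group generated by the shears $(x+v(y),y)$ and $(x,y+v(qx))$, with $v$ a real trigonometric polynomial. Its elements preserve area, commute with $R_{1/q}$, and extend as required. By compactness of $\mathcal A$, it suffices to show that the weak closure $\overline{\mathcal G}$ contains every $\kappa^a_{n,q}$.

The group $\overline{\mathcal G}$ contains these shears for all measurable $v$, and in particular it contains $U$. By (7), it remains to show that it contains $\chi^{[q]}$ for every $\chi\in\mathrm{Aut}(I)$.

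Divide the torus into $kq$ columns and $k$ rows, with $k\ge3$. Let $A$ shift one row by one box, in either direction. Let $B$ shift the $q$ columns in one residue class modulo $k$ by one box, in either direction. Both maps lie in $\overline{\mathcal G}$. Their supports meet in $q$ boxes $c$, and $ABA^{-1}B^{-1}$ is the product of the $q$ three-cycles $(c,Ac,Bc)$.

Hence $\chi^{[q]}\in\overline{\mathcal G}$ whenever $\chi$ is a three-cycle on an L-shaped triple of adjacent boxes of the $k\times k$ grid on $I$. These triples form a connected hypergraph, so the three-cycles generate the alternating group. Every grid permutation is even on the grid refined by a factor of two. Grid permutations are dense in $\mathrm{Aut}(I)$, so the claim follows. ∎

### 4.3 Convergence

**Proposition 7.** In either case of Lemma 6 there are numbers $\delta_n>0$, depending only on the choices up to and including $q_n$ and not on $\alpha$, with the following property. If the parameters are admissible for $\alpha$ and $\|q_n\alpha\|<\delta_n$ for all $n$, then models $f^a$ as in Theorem B exist. They are smooth in case (a) and real-analytic in case (b). In case (a) one can take $\delta_n=(C_nq_n^{C_n})^{-1}$, with $C_n$ determined before $q_n$ is chosen.

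*Proof.* Let $\Delta'$ be a complete metric for the weak topology on $\mathrm{Aut}(\mathbb T\times Y)$. We choose diffeomorphisms $h_n=h^a_n$ inductively. Suppressing $a$, put
$$\Psi_n=h_1\cdots h_n,\qquad\Phi_n=\Psi_nK_n^{-1}=\Psi_{n-1}(h_n\kappa_n^{-1})K_{n-1}^{-1}.$$
As $a$ ranges over $\mathcal A$, the map $\Psi_{n-1}$ takes finitely many values and $K_{n-1}$ ranges over a compact set. Also $\Delta(h_n\kappa_n^{-1},\mathrm{id})=\Delta(h_n,\kappa_n)$. So there is $\eta_n>0$, independent of $a$ and $q_n$, such that
$$\Delta(h_n,\kappa_n)<\eta_n\ \Longrightarrow\ \Delta'(\Phi_n,\Phi_{n-1})<2^{-n}.$$
Take $h_n$ from Lemma 6 with $\eta=\eta_n$ and $q=q_n$. Then $\Phi_n$ converges to an automorphism $\Phi$. Consequently
$$f_n:=\Psi_nR_\alpha\Psi_n^{-1}=\Phi_n(K_nR_\alpha K_n^{-1})\Phi_n^{-1}\longrightarrow\Phi\,\mathcal F(a)\,\Phi^{-1}\quad\text{weakly}. \tag{8}$$

Since $h_n$ commutes with $R_{1/q_n}$, the two families $\Psi_nR_t\Psi_n^{-1}$ and $\Psi_{n-1}R_t\Psi_{n-1}^{-1}$ agree when $t$ is a multiple of $1/q_n$.

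In case (a), embed $M$ in a Euclidean space to define norms. As maps of $(t,z)$, both families have $C^{n+1}$ norm at most $Cq_n^C$, with $C$ independent of $a$ and $q_n$. The mean value theorem gives
$$\|f_n^{\pm1}-f_{n-1}^{\pm1}\|_{C^n}\le2Cq_n^C\|q_n\alpha\|.$$
For $\delta_n$ of the stated form, this is less than $2^{-n}$. Then $f_n$ and $f_n^{-1}$ converge in $C^\infty$ to mutually inverse volume-preserving diffeomorphisms. The limit $f^a$ equals $R_\alpha$ on $\partial M$.

In case (b), the finitely many families are continuous in $t$, uniformly on the compact set $\{|\operatorname{Im}x|,|\operatorname{Im}y|\le n\}\subset(\mathbb C/\mathbb Z)^2$. Choose $\delta_n$ so that $\|q_n\alpha\|<\delta_n$ forces $f_n^{\pm1}$ and $f_{n-1}^{\pm1}$ to be $2^{-n}$-close there. Then the limit $f^a$ and its inverse are holomorphic on $(\mathbb C/\mathbb Z)^2$.

In both cases (8) gives $f^a\cong\mathcal F(a)$. The map $a\mapsto f^a$ is Borel, as a pointwise limit of finite-valued Borel maps. ∎

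**Proof of Theorem B.** If $\alpha$ is Liouville, then for all $C$ and $r$,
$$\liminf_{q\to\infty,\ r\mid q}q^C\|q\alpha\|=0.$$
So at each stage we can choose $q_n$ satisfying both (3) and $\|q_n\alpha\|<(C_nq_n^{C_n})^{-1}$. This proves part 1.

For part 2, fix all other choices as functions of the preceding $q_j$, so that $\delta_n=\delta_n(q_1,\dots,q_n)$. For each possible $(q_1,\dots,q_{n-1})$ and each $N\ge1$, consider the set of $\alpha$ for which some multiple $q\ge N$ of $r_{n-1}$ satisfies
$$\|q\alpha\|<\min\big(1/N,\ \delta_n(q_1,\dots,q_{n-1},q)\big).$$
These are countably many dense open sets. For irrational $\alpha$ in their intersection, we can choose the $q_n$ successively to satisfy (3) and $\|q_n\alpha\|<\delta_n$. ∎

## 5. Proof of Theorem C

We recall the definition from [FW2, §3.2], with indices starting at $1$. Given $k_n\ge2$ and an increasing sequence $l_n$ with $\sum1/l_n<\infty$, put
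$$q_1=1,\quad p_1=0,\quad q_{n+1}=k_nl_nq_n^2,\quad p_{n+1}=p_nq_nk_nl_n+1,\quad\alpha=\lim p_n/q_n.$$
Start with a finite alphabet $W_1$ and two spacer symbols $\mathtt b,\mathtt e$. The set $W_{n+1}$ consists of the words
$$\prod_{i=0}^{q_n-1}\prod_{j=0}^{k_n-1}\mathtt b^{\,q_n-i^*}\,w_j^{\,l_n-1}\,\mathtt e^{\,i^*},\qquad i^*=p_n^{-1}i\bmod q_n, \tag{9}$$
where $(w_0,\dots,w_{k_n-1})$ ranges over a set of *prewords* in $W_n^{k_n}$.

Each preword must contain every element of $W_n$. The prewords must also be *uniquely readable* over the alphabet $W_n$: one of them occurs in a concatenation of two only as the first or the second. The circular subshift $\mathbb K$ consists of the sequences all of whose finite subwords occur in words of $\bigcup W_n$.

We take $l_n>2q_n$. Then the sets $W_n$ are uniquely readable [FW2, §3.2].

**The words.** Let $|W_1|=3$. Each $W_n$ will have three distinct marked words $*_n,0_n,1_n$. Put
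$$c_n=|W_n|+1+n\,|F_1\cdots F_n|.$$
In the untwisted construction choose $L_n\ge2^nc_n$, and let $k_n=L_n$.

Fix a list of $W_n$ that starts with $*_n$. The prewords are all sequences in $W_n^{k_n}$ that begin with this list and contain no other $*_n$. They satisfy both requirements. Let $*_{n+1}$ come from a preword in which the list is followed by $1_n$, and mark any two other words as $0_{n+1},1_{n+1}$.

**Admissibility.** The number $r_n=k_nq_n$ divides $q_{n+1}$, and $r_n/q_{n+1}=1/(l_nq_n)$ is summable. Since $|\alpha-p_n/q_n|\le2/q_{n+1}$, we have $L_n\|q_n\alpha\|\le2/(l_nq_n)$. So $\alpha\in H$.

Each $p\in P_{n-1}$ equals $jp_n/q_n$ for some $0\le j<q_n$. By (2),
$$|p-j\alpha|_H\le\frac4{l_n}+\sum_{k\ge n}\frac2{l_k}\to0.$$
So the parameters are admissible. The number $\delta_n$ of Proposition 7 is determined before $l_n$ is chosen. Taking $l_n$ large therefore gives both smooth and real-analytic models.

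**The coding.** Fix an action $a$, and Borel sets $D_1,D_2,\dots$ separating the points of $Y_a$. Define maps $\mathbf w_n:Y_a\to W_n\setminus\{*_n\}$ recursively. Let $\mathbf w_1\equiv0_1$. The first $c_n$ entries of the preword of $\mathbf w_{n+1}(y)$ are, in order:

- the list of $W_n$;
- the word $0_n$;
- the bits $1_{D_i}(\gamma y)$ for $i\le n$ and $\gamma\in F_1\cdots F_n$, written with $0_n$ and $1_n$.

For $j\ge c_n$, entry $j$ is $\mathbf w_n(\gamma y)$, where $\omega_n(j)=(0,\gamma)$. Thus, for $z=(x,y)$ with $i_n(x)\ge c_n$, entry $i_n(x)$ of the preword of $\mathbf w_{n+1}(y_n)$ is $\mathbf w_n(y_{n-1})$.

Let $\pi_n(x)=p_n^{-1}\lfloor q_nx\rfloor\bmod q_n$. Place the word $\mathbf w_n(y_{n-1})$ on the integer interval $[-\pi_n(x),q_n-\pi_n(x))$. We check that these placements are eventually consistent.

Drop the index $n$ from $k,l,p,q$, and write
$$\pi_{n+1}(x)=iklq+jlq+h,\qquad0\le i<q,\quad0\le j<k,\quad0\le h<lq.$$
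Since $p_{n+1}/q_{n+1}=p/q+1/q_{n+1}$,
$$\frac{\lfloor q_{n+1}x\rfloor}{q_{n+1}}\equiv\frac{hp+i}q+\frac j{kq}+\frac h{q_{n+1}}\pmod1.$$
It follows that $i_n(x)=j$ and $\pi_n(x)\equiv h+i^*\pmod q$.

Compare this with (9). If $j\ge c_n$ and $2q\le h<(l-2)q$, then the $(n+1)$-st placement extends the $n$-th, and has a further copy of the same $n$-word on each side of it. Since $\pi_{n+1}$ is uniformly distributed, these conditions fail with probability at most $2^{-n}+4/l_n$. By Borel–Cantelli, the placements define a point $\Theta(z)\in\mathbb K$ for almost every $z$.

For almost every $z$ and all large $n$ we have $(\varphi_\alpha z)_{n-1}=(x+\alpha,y_{n-1})$. Also $\pi_n(x+\alpha)=\pi_n(x)+1$ off a set of measure at most $q_n|\alpha-p_n/q_n|+1/q_n$, which is summable. So $\Theta$ intertwines $\mathcal F(a)$ with the shift.

By unique readability and the flanking copies, $\Theta(z)$ determines $\pi_n(x)$ and $\mathbf w_n(y_{n-1})$ for all large $n$. The numbers $\pi_n(x)$ determine $x$. Next, $y=\gamma y_n$ for some $\gamma\in F_1\cdots F_n$ determined by $x$. So $\mathbf w_{n+1}(y_n)$ determines $1_{D_i}(y)$ for $i\le n$. Hence $\Theta$ is injective almost everywhere, and it is an isomorphism onto $(\mathbb K,\Theta_*\mu_a)$.

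Finally, the spacer pattern of $\Theta(z)$, which is the canonical circle factor of [FW2], depends only on $x$. So the joinings $\mathcal F(\rho)$ are synchronous. ∎

## 6. Proof of Corollary D

Let $S_{\rm fin}$ be the group of finitely supported permutations of $\mathbb N$. Take $a\in\mathrm{Act}(\Gamma)$, not necessarily ergodic. Let $a^+$ be the action of the amenable group $\Gamma\times S_{\rm fin}$ on $(Y^{\mathbb N},\nu^{\mathbb N})$ in which $\Gamma$ acts diagonally and $S_{\rm fin}$ permutes the coordinates. The map $a\mapsto a^+$ is continuous.

By the Hewitt–Savage law, $a^+$ is ergodic. By the same law and Fubini, the sets invariant under the stabilizer of $1$ in $S_{\rm fin}$ are exactly those depending only on the first coordinate. The group $\Gamma$ acts on these sets by $a$. Hence $a\cong b$ if and only if $a^+\cong b^+$.

Apply Theorems A and B to $\Gamma\times S_{\rm fin}$, in the twisted variant and with $\tau=\mathrm{id}$. Then $a\mapsto f^{a^+}$ is a Borel reduction of isomorphism on $\mathrm{Act}(\Gamma)$ to isomorphism of weakly mixing smooth, or real-analytic, diffeomorphisms.

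Conversely, regarding a weakly mixing diffeomorphism as an ergodic transformation is a Borel reduction. So is the inclusion of the ergodic transformations among all transformations. Taking $\Gamma=\mathbb Z$ gives the bireducibility.

Isomorphism of ergodic transformations is not classifiable by countable structures [FW0]. So neither is any relation to which it reduces. ∎
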